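\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{dfn}[theorem]{Definition}
\numberwithin{equation}{section}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Emb{\operatorname{Emb}}
\def\vol{\operatorname{vol}}

\title[Higher homotopy of spaces of ellipsoid embeddings]{Higher homotopy groups in the symplectic embedding problem for four-dimensional ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the space of symplectic embeddings of a four-dimensional ellipsoid $E$ into a polydisk, or into any convex toric domain $Y$. The inequalities $c_k(E)<c_k(Y)$ between ECH capacities, together with volume, are known to decide whether this space is nonempty, and it is then connected. We show that the same capacities determine exactly the first degree in which the space differs from $U(2)$. If the ball circumscribing $E$ lies in $Y$, the two are weakly equivalent. Otherwise they agree through degree $2\delta-2$, and a new class of infinite order appears in degree $2\delta-1$, where $\delta$ is the largest integer such that $c_{k+\delta-1}(E)<c_k(Y)$ for all $k\geq1$. We also prove packing stability for families: in a closed symplectic four-manifold with $b^+=1$, and in any fixed range of degrees, volume is the only constraint on families of packings by sufficiently small balls or thin ellipsoids.
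\end{abstract}
\maketitle

\section{Introduction}

Consider the closed ellipsoids and open polydisks
\[ E(a,b)=\left\{\frac{\pi|z_1|^2}{a}+\frac{\pi|z_2|^2}{b}\leq1\right\},\qquad P(a,b)=\{\pi|z_1|^2<a,\ \pi|z_2|^2<b\} \]
in $\C^2$. For $\alpha,\beta\geq1$, the function
\[ C_\beta(\alpha)=\inf\{\lambda\mid E(1,\alpha)\mbox{ embeds symplectically into }P(\lambda,\lambda\beta)\} \]
records where a space of symplectic embeddings becomes nonempty. Following the work of McDuff and Schlenk on the ball \cite{MS}, it was computed for $\beta=1$ in \cite{FM} and for integer $\beta$ in \cite{CFS}, and Usher \cite{U} found infinite staircases in its graph for infinitely many irrational $\beta$. Two general theorems accompany these computations. Hutchings' ECH capacities give sharp obstructions to embedding an ellipsoid into a convex toric domain, and the space of such embeddings is connected \cite{M2,M3,FM,CG}.

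Much less is known about the higher homotopy groups of this space. Chaidez and Munteanu \cite{CM} found essential tori in it for certain nested pairs of ellipsoids. For balls in closed rational surfaces there are detailed computations when the balls are few or when their capacities are suitably restricted \cite{LP,ALP,AKP1,AKP2}. In this paper we determine, for every ellipsoid and every convex toric domain, the first degree in which the embedding space differs from the space of its infinitesimal data. The answer is again read off from ECH capacities, now compared with a shift in the index. The existence and connectedness theorems just mentioned correspond to shift zero.

\subsection{Initial background and notation}\label{init}
Let $\mu(z)=(\pi|z_1|^2,\pi|z_2|^2)$, and let $B(r)=E(r,r)$. A \textbf{convex toric domain} will mean an open set $Y=\mu^{-1}(\Omega)$, where $\Omega\subset[0,\infty)^2$ is nonempty, bounded, relatively open, convex, and closed under decreasing either coordinate. Polydisks and interiors of ellipsoids are examples. We put $r_Y=\sup\{r\mid B(r)\subset Y\}$, which is the smaller of the two axis intercepts of $\Omega$. A \textbf{concave toric domain} is a compact set $X=\mu^{-1}(\Omega)$, where $\Omega$ is the region under the graph of a decreasing convex function joining the two positive axes. Ellipsoids are again examples. We write $tX$ for the domain with moment image $t\Omega$.

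Let $X$ be a disjoint union of $n$ concave toric domains and let $Y$ be a connected symplectic four-manifold. We denote by $\Emb(X,Y)$ the space of symplectic embeddings into $Y$ of neighborhoods of $X$, with the convention that a compact family is defined on a common neighborhood. For an ellipsoid this has the weak homotopy type of the usual space with its $C^\infty$ topology. Differentiating at the origins gives a map
\begin{equation}\label{fr} \Emb(X,Y)\to\operatorname{Fr}_n(Y) \end{equation}
to the space of symplectic frames at $n$ distinct ordered points. If $n=1$ and $Y$ is a convex toric domain then $\operatorname{Fr}_1(Y)\simeq U(2)$.

Fix Darboux charts around $n$ distinct points of $Y$, using the standard chart at the origin in the case just mentioned. Let $\Emb_0(X,Y)$ consist of the embeddings that agree with these charts near the origins. By rescaling, the space of germs of embeddings at the origins is equivalent to $\operatorname{Fr}_n(Y)$. Isotopies of germs extend to Hamiltonian isotopies of $Y$. Hence $\Emb_0(X,Y)$ is the homotopy fiber of (\ref{fr}).

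We write $c_k$ for the ECH capacities \cite{H1}. They are monotone under symplectic embeddings and satisfy $c_k^2/k\to4\vol$ on the domains considered here. The number $c_k(E(a,b))$ is the $(k+1)$st smallest of the numbers $bi+aj$ with $i,j\in\Z_{\geq0}$, counted with multiplicity.

\subsection{The first new homotopy group}
If an ellipsoid $E$ embeds into a convex toric domain $Y$, then so does a slightly larger one. Thus $\vol E<\vol Y$, and
\[ \delta(E,Y)=\max\{j\mid c_{k+j-1}(E)<c_k(Y)\mbox{ for all }k\geq1\} \]
is a positive integer. Our main result is the following.

\begin{theorem}\label{main}
Let $a\geq b$, and suppose that $E=E(a,b)$ embeds symplectically into the convex toric domain $Y$. Put $\delta=\delta(E,Y)$.
\begin{itemize}
\item[(i)] If $a<r_Y$, then $\Emb(E,Y)\to U(2)$ is a weak homotopy equivalence.
\item[(ii)] If $a\geq r_Y$, then $\Emb(E,Y)\to U(2)$ induces an isomorphism on $\pi_i$ for $i\leq2\delta-2$. On $\pi_{2\delta-1}$ it induces a surjection whose kernel contains an element of infinite order.
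\end{itemize}
\end{theorem}

For polydisks this places $C_\beta$ at the bottom of a hierarchy of functions
\[ C^{(j)}_\beta(\alpha)=\sup_{k\geq1}\frac{c_{k+j-1}(E(1,\alpha))}{c_k(P(1,\beta))},\qquad C_\beta=C^{(1)}_\beta\leq C^{(2)}_\beta\leq\cdots. \]

\begin{cor}\label{poly}
Let $E=E(1,\alpha)$ and $Y=P(\lambda,\lambda\beta)$, where $\alpha,\beta\geq1$.
\begin{itemize}
\item[(i)] If $\lambda\leq\alpha$ and $j\geq1$, then $\Emb_0(E,Y)$ is $(2j-2)$-connected if and only if $\lambda>C^{(j)}_\beta(\alpha)$.
\item[(ii)] If $\alpha$ is irrational and $C_\beta(\alpha)$ exceeds the volume bound $\sqrt{\alpha/2\beta}$, then for $\lambda$ slightly larger than $C_\beta(\alpha)$ the map $\pi_1\Emb(E,Y)\to\pi_1U(2)$ has infinite kernel.
\item[(iii)] If $3\leq\lambda\leq\alpha<2\beta\lambda^2$, then $\Emb(E,Y)\to U(2)$ is an isomorphism on $\pi_i$ for $i\leq2\lceil\lambda\rceil-4$, and has infinite kernel on $\pi_{2\lceil\lambda\rceil-3}$.
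\end{itemize}
\end{cor}

So every step of the staircases of \cite{FM} and \cite{U} carries new noncontractible loops of embeddings. By contrast, (iii) says that in the flexible range the degree of the first new class does not depend on $\alpha$ at all, even as $E$ approaches the full volume of $Y$.

\subsection{Other domains and targets}
The connectivity half of Theorem \ref{main} holds for more general domains.

\begin{theorem}\label{conn}
Let $X$ be a finite disjoint union of concave toric domains, and let $Y$ be a convex toric domain with $\vol X<\vol Y$. If $j\geq1$ and $c_{k+j-1}(X)<c_k(Y)$ for all $k\geq1$, then $\Emb_0(X,Y)$ is $(2j-2)$-connected.
\end{theorem}

The case $j=1$ is Cristofaro-Gardiner's theorem \cite{CG}. The same method gives a parametric version of packing stability. For single packings this phenomenon was discovered by Biran \cite{Bi}; see \cite{BH,Ed} for later developments.

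\begin{theorem}\label{stab}
Let $(M,\omega)$ be a closed connected symplectic four-manifold with $b^+=1$, and let $N\geq0$. There is $\ep>0$ with the following property. If $X$ is any finite disjoint union of concave toric domains of Gromov width at most $\ep$, and $\vol X<\vol M$, then $\Emb_0(X,M)$ is $N$-connected.
\end{theorem}

In particular the space of packings of $M$ by $n$ equal balls has the homotopy groups of the framed configuration space $\operatorname{Fr}_n(M)$ in a range that tends to infinity with $n$, however close the packings are to being full. For connectedness this goes back to McDuff \cite{M1}.

We prove the sharpness statement only for ellipsoids, and we do not compute the whole group $\pi_{2\delta-1}$ or the groups above it.

\subsection{Organization of the paper}
Section \ref{tools} collects tools, and Section \ref{connsect} proves the connectivity statements. Following an idea of McDuff \cite{M4} that also underlies \cite{LP,ALP,AKP1}, we replace a family of embeddings by a family of almost complex structures, and we enlarge a small embedded domain through taming forms. The curves that can prevent this occur only in a codimension that is bounded below by the shift in the ECH capacities.

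The enlargement is usually carried out by inflation. That requires control of the curves available for nongeneric almost complex structures, which has been obtained for rational surfaces of small Euler characteristic; see \cite{Z} and the discussion in \cite{AKP2}. We use instead Sullivan's duality between taming forms and positive currents \cite{Su}, and intersect the currents with Taubes' curves. These curves may be singular, reducible and multiply covered. The recent solution of the tamed-to-compatible problem \cite{O} concerns related cones, but is not used here.

Section \ref{findsect} finds the new class. We twist both $E$ and $Y$ by a circle action over $\C P^\delta$, and show that a family of embeddings would force an explicit Segre class to vanish. The use of family Seiberg--Witten invariants to detect families of symplectic forms is due to Kronheimer \cite{K}; see also \cite{LL2,Sm}.

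\section{Some tools}\label{tools}

We identify homology classes on closed four-manifolds with their Poincar\'e duals, and write $K$ for the canonical class.

\subsection{Toric models}\label{toric}
Call a convex lattice polygon $\Lambda\subset[0,\infty)^2$ \textbf{admissible} if it is closed under decreasing either coordinate and is not a point. Segments are allowed. Let $|\Lambda|$ be its number of lattice points, let $d(\Lambda)=\max_{(i,j)\in\Lambda}(i+j)$, and let
\[ \ell_\Omega(\Lambda)=\operatorname{area}(\Omega+\Lambda)-\operatorname{area}(\Omega)-\operatorname{area}(\Lambda). \]
For a convex toric domain $Y=\mu^{-1}(\Omega)$ and $k\geq1$, the formula of \cite{H2} reads
\begin{equation}\label{convexcap} c_k(Y)=\min\{\ell_\Omega(\Lambda)\mid\Lambda\mbox{ admissible},\ |\Lambda|\geq k+1\}. \end{equation}
The mixed area $\ell_\Omega(\Lambda)$ is monotone in $\Omega$, so comparison with a triangle gives
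\begin{equation}\label{ld} \ell_\Omega(\Lambda)\geq r_Y\,d(\Lambda). \end{equation}

Call $Y$ \textbf{Delzant} if $\bar\Omega$ is a Delzant polygon. Then $Y=M\setminus D$, where $(M,\omega)$ is a closed toric surface and $D$ is the union of the spheres over the edges not lying on the axes. Every convex toric domain is exhausted by Delzant ones. By chopping corners, these may be taken to have any prescribed finite set of rational outward normals in the closed first quadrant.

\begin{lemma}\label{nef}
If $Y=M\setminus D$ is Delzant and $0\neq L\in H_2(M;\Z)$ meets each component of $D$ nonnegatively, then there is an admissible $\Lambda$, with $d=d(\Lambda)$, such that
\[ \omega(L)=\ell_\Omega(\Lambda),\qquad L^2-K\cdot L=2|\Lambda|-2,\qquad L^2+K\cdot L+2\leq(d-1)(d-2). \]
\end{lemma}
\begin{proof}
The outward normals belonging to $D$ have nonnegative entries. So each of the two spheres over the axes is homologous to a nonnegative combination of components of $D$. Thus $L$ is nef, and is the class of the line bundle associated to an admissible polygon $\Lambda$. Now $\omega(L)$ is the mixed area, $L^2=2\operatorname{area}(\Lambda)$, and $-K\cdot L$ is the lattice perimeter, a segment being counted twice. The rest follows from Pick's formula, since $\Lambda$ has at most $(d-1)(d-2)/2$ interior lattice points.
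\end{proof}

For a concave toric domain $X$, let $\Gamma$ be the closure of $[0,\infty)^2\setminus\mu(X)$. Call $X$ \textbf{Delzant} if $\Gamma$ is a Delzant polyhedron with rational vertices. Every concave toric domain lies in the interior of arbitrarily close Delzant ones, and we may prescribe finitely many of their rational normals with positive entries.

The toric surface $\widetilde{\C}^2\to\C^2$ of a Delzant $\Gamma$ is an iterated blowup. Its exceptional set $S$ has one sphere $S_\nu$ for each bounded edge of $\Gamma$, where $\nu$ is the primitive inward normal. Let $F_1,F_2,\ldots$ be the total transforms of the successive exceptional curves, so that $F_1=\sum_\nu\min(\nu_1,\nu_2)S_\nu$. The \textbf{weight sequence} $w_1,w_2,\ldots$ of $X$ is determined by
\begin{equation}\label{weights} \sum_iw_iF_i=\sum_\nu\Big(\min_{p\in\Gamma}\langle\nu,p\rangle\Big)S_\nu. \end{equation}
The weights are positive, they are at most the Gromov width of $X$, and $\sum w_i^2=2\vol X$. By \cite{CCFHR},
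\begin{equation}\label{concavecap} c_k(X)=\max\left\{\sum m_iw_i\ \middle|\ m_i\in\Z_{\geq0},\ \sum\frac{m_i(m_i+1)}2\leq k\right\}. \end{equation}
For a disjoint union the same formula holds with the weight sequences concatenated.

Normalize $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that the standard form is $\omega_0=dd^cu$ with $u=\pi|z|^2$. Choose $N$ so that $N\Gamma$ has integer vertices, let the $z^q$ be monomial generators of the ideal spanned by the lattice points of $N\Gamma$, and put
\[ v=\frac1N\log\sum_q|z^q|^2. \]
The blowup of this ideal is $\widetilde{\C}^2$. So $dd^cv$ extends to a smooth semipositive form on $\widetilde{\C}^2$ in the class $-\sum w_iF_i$, and $\omega_0+t\,dd^cv$ is K\"ahler for all $t>0$.

\begin{lemma}\label{pot}
Let $X$ be a Delzant concave toric domain, let $V$ be a neighborhood of $X$, and let $0<t<1$. There is a smooth, torus-invariant, strictly plurisubharmonic function $h$ on $\C^2\setminus\{0\}$ such that $h=u$ outside a compact subset of $V$, and $h-u-tv$ is constant near the origin.
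\end{lemma}
\begin{proof}
Put
\[ g(z)=\sup_{p\in\Gamma}\ \sum_{i=1}^2p_i\left(1+\log\frac{\pi|z_i|^2}{p_i}\right). \]
The sum is concave in $p$, and its maximum over the whole quadrant is $u(z)$, attained at $p=\mu(z)$. So $g=u$ outside $X$, while for $z\in X$ the supremum may be taken over the bounded edges of $\Gamma$. It follows that $g$ is continuous and plurisubharmonic away from the origin, and that $g=v+O(1)$ near the origin.

Choose $t<t'<1$. On a bounded neighborhood of $X$ consider
\[ \max\{t'g+(1-t')u,\ u+tv-A\}. \]
This is continuous and strictly plurisubharmonic. Near the origin it equals the second entry. If the constant $A$ is large, it equals $u$ outside $X$. Now smooth it on a compact subset of $V\setminus\{0\}$ by Richberg's theorem \cite[Chapter I]{D}, and average over the torus.
\end{proof}

\subsection{Positive currents}
Let $(Z,J)$ be a closed almost complex four-manifold with a Hermitian metric. Let $\mathbb P$ be the bundle of complex lines in $TZ$, each regarded as a unit bivector $\Pi$. A \textbf{positive current} $T$ is a functional $T(\theta)=\int_{\mathbb P}\theta(\Pi)\,d\sigma$ on two-forms, where $\sigma$ is a finite measure. We write $\|T\|$ for the projection of $\sigma$ to $Z$. If $T$ is closed, the usual monotonicity formula gives
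\begin{equation}\label{mono} \|T\|(B_r(x))\leq\kappa r^2 \end{equation}
for all metric balls. Here and below $\kappa$ denotes various constants. (In coordinates with $J(x)$ standard, Stokes' theorem shows that $m(r)=T(1_{B_r}\omega_0)$ satisfies $m(r)\leq\frac r2(1+\kappa r)m'(r)$.)

By a \textbf{curve} we mean the image of a simple $J$-holomorphic map from a closed connected Riemann surface. It is embedded away from finitely many points \cite{MSa}. The following is classical for integrable $J$; compare \cite{El} for the almost complex case.

\begin{lemma}\label{pos}
Let $T$ be a closed positive current and $C$ a curve. Then the restriction of $T$ to $C$ is $\lambda[C]$ for a constant $\lambda\geq0$. If $\lambda=0$ then $T\cdot C\geq0$.
\end{lemma}
\begin{proof}
Let $f\co\Sigma\to Z$ parametrize $C$. Choose finitely many vector fields $V_i$ spanning $TZ$, and let $f_y$ be the composition of $f$ with the time-one flow of $\sum y_iV_i$. Choose a smooth probability density on $\{|y|<1\}$, compactly supported and positive near $0$, and rescale it to a density on $\{|y|<\ep\}$. For each $z\in\Sigma$ the map $y\mapsto f_y(z)$ is a submersion near $0$. Disintegrate the density along this map into measures $\nu_{z,x}$ on the fibers, $x\in Z$. Then $\nu_{z,x}$ vanishes unless $\operatorname{dist}(f(z),x)\leq\kappa\ep$. Its mass is at most $\kappa\ep^{-4}$, and it is at least $\kappa^{-1}\ep^{-4}$ if $\operatorname{dist}(f(z),x)\leq\kappa^{-1}\ep$.

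The average of the cycles $f_y$ is a smooth closed form $\tau_\ep$ in the class of $C$. On a complex line $\Pi$ at $x$ its value is
\[ \tau_\ep(\Pi)=\int_\Sigma\int\vol(\Pi\wedge\partial_1f_y\wedge\partial_2f_y)\,d\nu_{z,x}(y)\,dz, \]
where $\partial_1,\partial_2$ is an oriented orthonormal frame of $\Sigma$. We have $\partial_2f_y=J\partial_1f_y+O(\ep)$. So if $\xi$ is the component of $\partial_1f_y$ orthogonal to $\Pi$, the integrand is $|\xi|^2+O(\ep|\xi|)\geq\frac12|\xi|^2-\kappa\ep^2$. Therefore
\begin{equation}\label{key}
T\cdot C\geq\frac12\int_{\mathbb P}\int_\Sigma\int|\xi|^2\,d\nu_{z,x}\,dz\,d\sigma-\kappa\int_\Sigma\frac{\|T\|(B_{\kappa\ep}(f(z)))}{\ep^2}\,dz.
\end{equation}

The integrand in the last term is bounded by (\ref{mono}). So small discs around the critical points of $f$ contribute arbitrarily little to that term, uniformly in $\ep$. On their complement $f$ is an immersion, and by Fubini's theorem the contribution is at most a constant times the $\|T\|$-measure of the $\kappa\ep$-neighborhood of $C$. If $\|T\|(C)=0$ this tends to zero, and we obtain $T\cdot C\geq0$.

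In general, (\ref{key}) shows that the triple integral stays bounded as $\ep\to0$. Near an embedded point of $C$ take coordinates $(\zeta,w)$ with $C=\{w=0\}$, and let $\vartheta(\Pi)$ be the norm of $dw|_\Pi$. The complex line through $\partial_1f_y$ is within $O(\ep)$ of $\ker dw$, so $|\xi|\geq\kappa^{-1}\vartheta-\kappa\ep$. The lower bound on the mass of $\nu_{z,x}$ now gives, on a smaller chart,
\begin{equation}\label{tilt} \int_{\{|w|\leq\ep\}}\vartheta^2\,d\sigma\leq\kappa\ep^2. \end{equation}
In particular $\Pi=TC$ for $\sigma$-almost every line based on $C$.

Let $\gamma$ be a compactly supported one-form in the variable $\zeta$. Let $\varphi_\ep(w)$ be a cutoff, equal to $1$ near $0$ and supported in $\{|w|\leq\ep\}$, with $|d\varphi_\ep|\leq\kappa/\ep$. By (\ref{tilt}) and the Cauchy--Schwarz inequality,
\[ |T(d\varphi_\ep\wedge\gamma)|\leq\kappa\,\|T\|(\{0<|w|\leq\ep\})^{1/2}\to0. \]
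Since $T(d(\varphi_\ep\gamma))=0$, the restriction of $T$ to $C$ annihilates $d\gamma$. So it is a locally constant multiple of $[C]$ on the embedded part of $C$. That part is connected, and points carry no mass by (\ref{mono}).
\end{proof}

\subsection{Consequences of Seiberg--Witten theory}
The first fact we need combines the wall-crossing formula with Taubes' existence theorem; see \cite{T2,LL1}.

\begin{theorem}[Taubes, Li--Liu]\label{taubes}
Let $(Z,\Theta)$ be a closed connected symplectic four-manifold with $b^+=1$, and let $J$ be any compatible almost complex structure. If $e\in H^2(Z;\Z)$ has $e^2>0$ and $e\cdot[\Theta]>0$, then some positive multiple of $e$ is a finite sum of classes of curves with positive multiplicities.
\end{theorem}

\begin{prop}\label{nakai}
In this setting, suppose that $e\in H^2(Z;\R)$ satisfies $e^2>0$ and $e\cdot[\Theta]>0$, and is nonnegative on all curves. Then $e\cdot T\geq0$ for every closed positive current $T$.
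\end{prop}
\begin{proof}
The classes of taming forms make up an open cone. Adding an arbitrarily small such class preserves the hypotheses, so we may assume that $e$ is rational. Then $e=\sum n_iC_i$ for distinct curves $C_i$ and numbers $n_i>0$. By Lemma \ref{pos} we can write $T=\sum\lambda_i[C_i]+T'$, where $\lambda_i\geq0$ and $T'$ is a closed positive current giving no mass to any $C_i$. By the same lemma, $e\cdot T=\sum\lambda_i\,e\cdot C_i+\sum n_i\,C_i\cdot T'\geq0$.
\end{proof}

The second fact concerns families. For $\mathcal D\in K^0(B)$ let $s_j(\mathcal D)\in H^{2j}(B;\Q)$ denote the components of the inverse of the total Chern class.

\begin{prop}\label{family}
Let $\mathcal Z\to B$ be a smooth bundle over a closed simply connected manifold, whose fiber is a closed simply connected four-manifold with $b^+=1$. Let $J$ be a fiberwise almost complex structure, and let $\mathcal L\to\mathcal Z$ be a line bundle with class $e$ on the fiber. Suppose that the index $\mathcal D\in K^0(B)$ of the fiberwise operator $\bar\partial+\bar\partial^*$ twisted by $\mathcal L$ has rank $1-j$, with $j\geq1$. If there are fiberwise symplectic forms $\Theta,\Theta'$ compatible with $J$ such that
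\[ e\cdot[\Theta]<0\qquad\mbox{and}\qquad(K-e)\cdot[\Theta']<0, \]
then $s_j(\mathcal D)=0$.
\end{prop}
\begin{proof}
Twist the canonical spin$^c$ structure of $J$ by $\mathcal L$. The classes $[\Theta]$ and $[\Theta']$ have positive product, so they determine the same orientation of the line bundle $H^+\to B$. There are two chambers of metrics and perturbations, with family Seiberg--Witten invariants $SW^\pm\in H^{2j}(B;\Q)$. Since $b_1=0$ and $b^+=1$, the family wall-crossing formula \cite{LL2,BK} states that
\[ SW^+-SW^-=\pm s_j(\mathcal D). \]
Taubes' constraint \cite{T1} says that the equations perturbed by a large multiple of $\Theta$ have no solutions when $e\cdot[\Theta]<0$. His estimate is uniform over the compact base, so $SW^+=0$. Charge conjugation interchanges the two chambers and replaces $e$ by $K-e$. The same constraint applied to $\Theta'$ therefore gives $SW^-=0$.
\end{proof}

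\section{Proof of the connectivity theorems}\label{connsect}

\subsection{A criterion for contracting a family}\label{crit}
Let $(M,\omega)$ be closed and connected with $b^+=1$. Either $D$ is empty, or $M\setminus D$ is a Delzant convex toric domain as in Section \ref{toric}. Let $X^+$ be a finite disjoint union of Delzant concave toric domains with $\vol X^+<\vol M$. Choose small disjoint closed balls in the fixed Darboux charts, one for each component, and call their union $U\subset M\setminus D$. All local constructions below are made in each of these balls, and $O$ denotes the set of their centers.

Let $\widetilde M\to M$ be obtained by replacing each ball by the corresponding part of $\widetilde{\C}^2$, and let $S$ be the exceptional set. Let $\chi$ be a torus-invariant cutoff, supported in the interior of $U$ and equal to $1$ near $O$. The form
\[ \Theta_t=\omega+t\,dd^c(\chi v) \]
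extends smoothly to $\widetilde M$, and its class is $a_t=[\omega]-t\sum w_iF_i$.

Let $\mathcal J$ be the contractible space of $\omega$-compatible almost complex structures that are standard on $U$ and agree with a fixed toric complex structure on a small closed neighborhood of $D$. Each $J\in\mathcal J$ lifts to $\widetilde M$. The lift is compatible with $\Theta_\ep$ for small $\ep>0$, and is tamed near $S\cup D$ by $\Theta_t$ for every $t>0$.

\begin{dfn}
A $J$-holomorphic curve in $\widetilde M$ is \textbf{obstructing} if its class $A$ satisfies $a_1\cdot A<0$. Its \textbf{index} is $I(A)=A^2-K\cdot A$.
\end{dfn}

An obstructing curve is not contained in $S\cup D$. Write $A=L-\sum m_iF_i$ with $L\in H_2(M;\Z)$. By positivity of intersections, $m_i\geq0$ and $L$ meets each component of $D$ nonnegatively. Moreover
\begin{gather}
0<\omega(L)<\sum m_iw_i,\label{obs}\\
I(A)=L^2-K\cdot L-\sum m_i(m_i+1),\label{ind}\\
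\sum m_i(m_i-1)\leq L^2+K\cdot L+2,\label{adj}
\end{gather}
the last being the adjunction inequality.

For $0<t<1$ and $J\in\mathcal J$, let $\mathcal A_t(J)$ be the set of one-forms $\eta$, compactly supported in $\widetilde M\setminus(S\cup D)$, such that $\Theta_t+d\eta$ tames $J$. This set is convex, and an element of it remains in $\mathcal A_t(J')$ for all $J'\in\mathcal J$ close to $J$.

\begin{prop}\label{tame}
If $J$ has no obstructing curve, then $\mathcal A_t(J)$ is nonempty for every $0<t<1$.
\end{prop}
\begin{proof}
Take $0<\ep<t$ small. The volume assumption gives $a_1^2>0$ and $a_1\cdot a_\ep>0$. By Proposition \ref{nakai}, $a_1$ is nonnegative on closed positive currents. Since $a_t$ lies strictly between $a_1$ and the taming class $a_\ep$, we have $a_t\cdot T>0$ for every nonzero closed positive current $T$.

Regard two-forms as continuous functions on $\mathbb P$. If $\mathcal A_t(J)$ were empty, the affine space of forms $\Theta_t+d\eta$ would miss the open cone of positive functions. The Hahn--Banach theorem would then give a nonzero positive current $T$ that is closed on $\widetilde M\setminus(S\cup D)$ and has $T(\Theta_t)\leq0$. Let $T'$ be the restriction of $T$ to $\widetilde M\setminus(S\cup D)$. As $\Theta_t$ tames $J$ along $S\cup D$, we have $T'\neq0$ and $T'(\Theta_t)\leq0$.

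Now $J$ is integrable near $S\cup D$. The Skoda--El Mir theorem \cite[Chapter III]{D} says that a closed positive current of finite mass on the complement of an analytic set remains closed when extended by zero. So $T'$ is closed on $\widetilde M$, which is a contradiction.
\end{proof}

\begin{prop}\label{contract}
Let $X$ be a disjoint union of concave toric domains, each contained in the interior of the corresponding component of $X^+$. Let $k\geq-1$. Suppose that, for all choices of $U$ and $\mathcal J$, every obstructing curve has $I(A)<-(k+1)$. Then every family $\{\phi_b\}_{b\in S^k}$ in $\Emb_0(X^+,M\setminus D)$ restricts to a family that extends over the disc $B^{k+1}$ in $\Emb_0(X,M\setminus D)$.
\end{prop}

For $k=-1$ the conclusion is that $\Emb_0(X,M\setminus D)$ is nonempty.

\begin{proof}
We may assume that the family is smooth and is defined on a neighborhood $V$ of $X^+$. Take $U$ so small that all the $\phi_b$ agree with the fixed charts on $U$. Choose $t<1$ so that $\mu(X)$ is disjoint from $t\Gamma$, and let $h$ be as in Lemma \ref{pot}.

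\emph{Step 1: almost complex structures.} For $b\in S^k$ choose $J_b\in\mathcal J$, depending smoothly on $b$, so that $\phi_b$ is holomorphic on a neighborhood of $X^+$ containing the support of $h-u$. Put
\[ \eta_b=(\phi_b)_*\,d^c(h-u-t\chi v). \]
Then $\Theta_t+d\eta_b$ equals $(\phi_b)_*dd^ch$ on the image of $\phi_b$, and equals $\omega$ elsewhere. Hence $\eta_b\in\mathcal A_t(J_b)$.

Extend the $J_b$ over $B^{k+1}$ and perturb the whole family slightly in $\mathcal J$, keeping $\eta_b\in\mathcal A_t(J_b)$ for $b\in S^k$. An obstructing curve meets $S$ by (\ref{obs}), and by the maximum principle it does not lie over $U$. So it has injective points in the region where $J$ may be perturbed. Simple curves of genus $g$ in class $A$, with varying complex structure on the domain, have expected dimension $2(g-1-K\cdot A)$. By adjunction this is at most $I(A)$. The usual transversality theorem for simple curves \cite{MSa} therefore shows that a generic $(k+1)$-parameter family contains no obstructing curve.

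By Proposition \ref{tame} every $\mathcal A_t(J_b)$ is now nonempty. Convexity and a partition of unity on $B^{k+1}$ extend the $\eta_b$ to a smooth family $\eta_b\in\mathcal A_t(J_b)$, vanishing on a fixed neighborhood of $S\cup D$.

\emph{Step 2: blowing down.} Choose $R$ so large that $\chi=1$ and all the $\eta_b$ vanish near the small set $W=\{v\leq-R\}\subset U$. Let $\rho$ be a smooth convex nondecreasing function that is constant near $-\infty$ and is the identity on $[-R,\infty)$. Define smooth forms on $M$ by
\[ \zeta_b=t\,d^c(\chi\rho(v))+\eta_b,\qquad\omega_b=\omega+d\zeta_b. \]
The $\zeta_b$ vanish near $O\cup D$. The form $\omega_b$ tames $J_b$, since it equals $\Theta_t+d\eta_b$ outside $W$ and equals the K\"ahler form $dd^c(u+t\rho(v))$ near $W$.

This last form is defined on all of $\C^2$ and is torus-invariant. Its moment map $\mu'$ is the gradient of $u+t\rho(v)$ in the variables $\log|z_i|^2$. Each $\mu'_i/\pi|z_i|^2$ is smooth and at least $1$, so
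\[ G(z)=\left(z_i\sqrt{\mu'_i(z)/\pi|z_i|^2}\right)_{i=1,2} \]
is a symplectomorphism from $(\C^2,dd^c(u+t\rho(v)))$ to $(\C^2,\omega_0)$. It is the identity near the origin. The gradient of $v$ is a convex combination of points of $\Gamma$, so $\mu'$ takes values in $t\Gamma$ outside $W$. Hence $G^{-1}(X)\subset W$, and $G^{-1}$ embeds $X$ symplectically into $(M,\omega_b)$.

\emph{Step 3: Moser's method.} The forms $\omega+s\,d\zeta_b$, $0\leq s\leq1$, all tame $J_b$ and so are symplectic. Moser's method with the primitives $\zeta_b$ gives diffeomorphisms $f_b$ with $f_b^*\omega_b=\omega$, equal to the identity near $O\cup D$. Thus
\[ \psi_b=f_b^{-1}\circ G^{-1}|_X,\qquad b\in B^{k+1}, \]
is a family in $\Emb_0(X,M\setminus D)$.

For $b\in S^k$, the form $\zeta_b$ is supported in the image of $\phi_b$. In that chart it is a combination of the angle forms $d\theta_i$ with torus-invariant coefficients. So the Moser flow is equivariant and preserves the angles, as does $G$. It follows that $\phi_b^{-1}\psi_b$ is an equivariant, angle-preserving symplectic embedding that is the identity near the origin. Such a map preserves $\mu$ and is therefore the identity. Hence $\psi_b=\phi_b|_X$ for $b\in S^k$.
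\end{proof}

\subsection{Verifying the criterion}
A compact family in $\Emb_0(X,Y)$ extends to every sufficiently close Delzant enlargement $X^+$ of $X$. If $Y$ is a convex toric domain, the family also takes values in every sufficiently large Delzant subdomain $Y'=M\setminus D$. So it suffices to verify the hypothesis of Proposition \ref{contract} for such approximations.

\begin{proof}[Proof of Theorem \ref{conn}]
The ratios $c_{k+j-1}(X)/c_k(Y)$ are less than $1$ and converge to $\sqrt{\vol X/\vol Y}<1$. They are therefore bounded away from $1$, and for close approximations we still have $\vol X^+<\vol Y'$ and $c_{k+j-1}(X^+)\leq c_k(Y')$ for all $k\geq1$.

Consider an obstructing curve, and let $\Lambda$ be the polygon that Lemma \ref{nef} associates to $L$. Put $p=|\Lambda|-1\geq1$ and $q=\sum m_i(m_i+1)/2$. By (\ref{concavecap}), (\ref{obs}) and (\ref{convexcap}),
\[ c_q(X^+)\geq\sum m_iw_i>\omega(L)\geq c_p(Y')\geq c_{p+j-1}(X^+). \]
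Hence $q\geq p+j$, and (\ref{ind}) gives $I(A)=2(p-q)\leq-2j$. So Proposition \ref{contract} applies to spheres of all dimensions $-1\leq k\leq2j-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Choose $a<r<r_Y$, and take the approximations with $X^+\subset B(r)$ and $r_{Y'}>r$. Suppose there is an obstructing curve, with polygon $\Lambda$. By (\ref{adj}) and Lemma \ref{nef} we have $m_1\leq d(\Lambda)$.

Since $(r,0)$ and $(0,r)$ lie in $\Gamma$, formula (\ref{weights}) shows that $rF_1-\sum w_iF_i$ is a nonnegative combination of the $S_\nu$. It thus meets the curve nonnegatively. With (\ref{ld}) this gives
\[ \sum m_iw_i\leq rm_1\leq r\,d(\Lambda)\leq\omega(L), \]
contrary to (\ref{obs}). So there are no obstructing curves at all, and $\Emb_0(E,Y)$ is weakly contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stab}]
Take $D=\varnothing$. For close approximations, $\vol X^+<\vol M$ and all $w_i\leq2\ep$. Suppose there is an obstructing curve with $I(A)\geq-(N+1)$. Since $b^+=1$, the form is negative definite on $[\omega]^\perp$, and so
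\[ [\omega]^2L^2\leq\omega(L)^2<\sum w_i^2\sum m_i^2<[\omega]^2\sum m_i^2. \]
Thus $A^2<0$, and (\ref{ind}) yields $\sum m_i\leq N+1-K\cdot L$. By (\ref{obs}),
\begin{equation}\label{small} \omega(L)<2\ep(N+1-K\cdot L). \end{equation}

Also (\ref{ind}) and (\ref{adj}) give $L^2-K\cdot L\geq-(N+1)$ and $L^2+K\cdot L\geq-2$, whence $2L^2\geq-(N+3)$. Fix a norm on $H_2(M;\R)$. Negative definiteness on $[\omega]^\perp$ shows that all classes with this lower bound on the square and with $\omega(L)>0$ satisfy $\|L\|\leq\kappa(1+\omega(L))$. In particular only finitely many integral ones, modulo torsion, have $\omega(L)\leq1$. So $\omega(L)$ is bounded away from zero on them, and $N+1-K\cdot L\leq\kappa'\omega(L)$ for a constant $\kappa'$ depending only on $(M,\omega)$ and $N$. This contradicts (\ref{small}) when $2\ep\kappa'<1$. Proposition \ref{contract} then applies for all $k\leq N$.
\end{proof}

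\section{Finding the new classes}\label{findsect}

Throughout this section $E=E(a,b)$ embeds into $Y=\mu^{-1}(\Omega)$, with $a\geq b$ and $a\geq r_Y$, and $\delta=\delta(E,Y)$. After exchanging the coordinates on $Y$ if necessary, we assume that $r_Y$ is the intercept of $\Omega$ on the first axis.

\subsection{Two sets of lattice points}
For $N>0$ let $\Delta(N)=\{(i,j)\in\Z_{\geq0}^2\mid bi+aj<N\}$. Then $c_k(E)<N$ if and only if $|\Delta(N)|\geq k+1$. So by (\ref{convexcap}),
\begin{equation}\label{delta}
\delta=\min_{\Lambda\ \mathrm{admissible}}\delta(\Lambda),\qquad\mbox{where }\ \delta(\Lambda)=|\Delta(\ell_\Omega(\Lambda))|-|\Lambda|+1.
\end{equation}
From now on we identify a polygon with its set of lattice points.

\begin{lemma}\label{minimizer}
The minimum in (\ref{delta}) is attained by a polygon $\Lambda$ that is not contained in $\Delta(\ell_\Omega(\Lambda))$.
\end{lemma}
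\begin{proof}
Write $r=r_Y$. The segment $\Lambda_0=\{0\}\times[0,1]$ has $\ell_\Omega(\Lambda_0)=r\leq a$. So $\Lambda_0\not\subset\Delta(r)$, and $\delta(\Lambda_0)=\lceil r/b\rceil-1$. As $\delta\geq1$, we have $r>b$.

Now suppose that $\Lambda\subset\Delta(\ell_\Omega(\Lambda))$, and put $d=d(\Lambda)\geq1$. By (\ref{ld}), all the points $(i,0)$ with $d<i<rd/b$ belong to $\Delta(\ell_\Omega(\Lambda))\setminus\Lambda$. Hence
\[ \delta(\Lambda)\geq\lceil rd/b\rceil-d\geq\lceil r/b\rceil-1=\delta(\Lambda_0). \]
So if such a $\Lambda$ attains the minimum, then so does $\Lambda_0$.
\end{proof}

Fix $\Lambda$ as in the lemma, and put $N=\ell_\Omega(\Lambda)$ and $\Delta=\Delta(N)$. The function $bi+aj$ is less than $N$ on $\Delta\setminus\Lambda$ and at least $N$ on $\Lambda\setminus\Delta$. Both sets are finite. We can therefore choose integers $p,q$, with ratio close to $b/a$, such that each value of
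\[ \gamma(i,j)=pi+qj \]
on $\Delta\setminus\Lambda$ is less than each of its values on $\Lambda\setminus\Delta$.

\begin{lemma}\label{segre}
The coefficient of $x^\delta$ in
\[ \frac{\prod_{m\in\Delta\setminus\Lambda}(1+\gamma(m)x)}{\prod_{m\in\Lambda\setminus\Delta}(1+\gamma(m)x)} \]
is nonzero.
\end{lemma}
\begin{proof}
Since $|\Delta|-|\Lambda|=\delta-1$, this is the coefficient of $y^{-1}$ in the expansion at infinity of
\[ \prod_{\Delta\setminus\Lambda}(y+\gamma(m))\Big/\prod_{\Lambda\setminus\Delta}(y+\gamma(m)). \]
Residues are unchanged by translating $y$, so we may add a constant to $\gamma$. Choose it to make $\gamma$ negative on $\Delta\setminus\Lambda$ and positive on $\Lambda\setminus\Delta$. After replacing $x$ by $-x$, the series becomes $\prod(1+|\gamma(m)|x)/\prod(1-|\gamma(m)|x)$. The product in the denominator is nonempty, so every coefficient is positive.
\end{proof}

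\subsection{Twisting by a circle action}
Let $S^1$ act on $\C^2$ with weights $(p,q)$. It preserves $E$ and $Y$, and acts on $\Emb_0(E,Y)$ by conjugation.

\begin{prop}\label{noequi}
There is no $S^1$-equivariant map $S^{2\delta+1}\to\Emb_0(E,Y)$, where the sphere carries the Hopf action.
\end{prop}
\begin{proof}
Suppose that $\{\phi_y\}_{y\in S^{2\delta+1}}$ is one. We may take it to be smooth. We will construct a family that contradicts Proposition \ref{family}.

\emph{The manifold and the line bundle.} Let $\mathfrak a\subset\C[z_1,z_2]$ be the ideal spanned by the monomials $z_1^iz_2^j$ with $bi+aj\geq N$. It is integrally closed, and the monomials in $\Delta$ form a basis of its quotient. Choose $\ep>0$ and a Delzant concave domain $X^+\supset(1+\ep)E$ such that the family extends to a neighborhood of $X^+$. We arrange that the normals of $X^+$ include those of the Newton polyhedron of $\mathfrak a$. Choose a Delzant subdomain $M\setminus D\subset Y$ that contains all the images, and whose normals include those of $\Lambda$. Form $\widetilde M$ as in Section \ref{crit}, with a ball $U$ on which every $\phi_y$ is the identity.

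The polygon $\Lambda$ defines a nef equivariant line bundle $L$ on $M$, with $0<\omega(L)\leq N$. Its sections are spanned by the monomials in $\Lambda$, and its higher cohomology vanishes. The pullback of $\mathfrak a$ to $\widetilde M$ is an invertible sheaf $\mathcal O(-\sum m_iF_i)$. Its direct image is $\mathfrak a$, and its higher direct images vanish. So the equivariant line bundle $\mathcal L=L\otimes\mathcal O(-\sum m_iF_i)$ on $\widetilde M$ has Euler characteristic
\begin{equation}\label{char} \sum_{m\in\Lambda}z^m-\sum_{m\in\Delta}z^m \end{equation}
in the representation ring of the torus. Let $e=L-\sum m_iF_i$ be its class.

\emph{The area of $e$.} Let $l_\nu$ be the lattice length of the bounded edge of the Newton polyhedron of $\mathfrak a$ with normal $\nu$, or zero if there is none. Then $l_\nu=-\sum m_iF_i\cdot S_\nu$, and (\ref{weights}) gives
\[ \sum m_iw_i=\sum_\nu l_\nu\min_{\Gamma}\langle\nu,\cdot\rangle\geq(1+\ep)\sum_\nu l_\nu\min(a\nu_1,b\nu_2). \]
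Traversed from the second axis to the first, the edges have vectors $l_\nu(\nu_2,-\nu_1)$, and those with $a\nu_1>b\nu_2$ come first. The last sum therefore equals $bi+aj$, where $(i,j)$ is the vertex at which these edges end. This is at least $N$. Choosing $t<1$ with $t(1+\ep)>1$, we obtain
\begin{equation}\label{neg} a_t\cdot e=\omega(L)-t\sum m_iw_i<0. \end{equation}

\emph{The family.} Let $\mathcal Z=S^{2\delta+1}\times_{S^1}\widetilde M$, a bundle over $\C P^\delta$, and let $h$ be as in Lemma \ref{pot}. Choose an equivariant family of $\omega$-compatible structures $J_y$ on $M$ for which $\phi_y$ is holomorphic near $X^+$ and near the support of $h-u$. This is possible because the space of choices for each $y$ is contractible. The $J_y$ are standard on $U$, and so they induce a fiberwise almost complex structure on $\mathcal Z$.

It is compatible with two fiberwise symplectic forms. The first is induced by the equivariant family $\omega+(\phi_y)_*dd^c(h-u)$, and has class $a_t$. The second is induced by $\Theta_s$ for small $s>0$, and has class $a_s$. Since $M$ is toric we have $K\cdot[\omega]<0$ on $M$, and hence
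\[ (K-e)\cdot a_s=K\cdot[\omega]-\omega(L)+O(s)<0. \]
Together with (\ref{neg}), this verifies the two inequalities in Proposition \ref{family}.

The family $J_y$ can be deformed equivariantly, keeping it standard on $U$, to a constant torus-invariant structure. So $\mathcal D$ is the virtual bundle on $\C P^\delta$ associated to the equivariant index of $\mathcal L$. By the Atiyah--Bott formula this index depends only on the weights at the fixed points, and so it equals (\ref{char}). In particular $\mathcal D$ has rank $1-\delta$. For a suitable generator $x$ of $H^2(\C P^\delta;\Z)$, the inverse of its total Chern class is the series in Lemma \ref{segre}. Thus $s_\delta(\mathcal D)\neq0$, contradicting Proposition \ref{family}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
By Theorem \ref{conn}, the space $\mathcal E=\Emb_0(E,Y)$ is $(2\delta-2)$-connected. This gives the isomorphisms and the surjection.

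Suppose that every element of $\pi_{2\delta-1}(\mathcal E)$ has finite order. An equivariant map $S^{2\delta+1}\to\mathcal E$ is the same as a section of $S^{2\delta+1}\times_{S^1}\mathcal E\to\C P^\delta$. For $\delta\geq2$ the only obstruction to a section is a class in $H^{2\delta}(\C P^\delta;\pi_{2\delta-1}(\mathcal E))$, which has some finite order $n$. Replacing $(p,q)$ by $(np,nq)$ pulls the bundle back by the map that raises the homogeneous coordinates to the $n$th power. This multiplies the obstruction by $n^\delta$ and so kills it. For $\delta=1$ the obstruction is the class of an orbit in $\pi_1(\mathcal E)$, and the same replacement raises it to its $n$th power.

The weights $(np,nq)$ still separate $\Delta\setminus\Lambda$ from $\Lambda\setminus\Delta$, so in either case we contradict Proposition \ref{noequi}. Hence $\pi_{2\delta-1}(\mathcal E)$ has an element of infinite order. Since $\pi_{2\delta}(U(2))$ is finite, its image in $\pi_{2\delta-1}\Emb(E,Y)$ also has infinite order, and this image maps to zero in $\pi_{2\delta-1}U(2)$.
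\end{proof}

\subsection{The case of polydisks}

\begin{proof}[Proof of Corollary \ref{poly}]
Here $r_Y=\lambda$. As in the proof of Theorem \ref{conn}, the inequality $\lambda>C_\beta^{(j)}(\alpha)$ holds if and only if $\vol E<\vol Y$ and $c_{k+j-1}(E)<c_k(Y)$ for all $k\geq1$. So (i) follows from Theorems \ref{main} and \ref{conn}.

In (ii), the supremum defining $C_\beta^{(1)}(\alpha)$ exceeds the limit of its terms, and so it is attained. Since $\alpha$ is irrational, the $c_k(E)$ are strictly increasing. Hence $C^{(2)}_\beta(\alpha)>C_\beta(\alpha)$, and $\delta=1$ for $\lambda$ slightly above $C_\beta(\alpha)$. Moreover $C_1(2)=1$ by \cite{FM}, so that $C_\beta(\alpha)\leq\max\{1,\alpha/2\}<\alpha$. Thus Theorem \ref{main}(ii) applies.

For (iii) we must show that the minimum in (\ref{delta}) is $\lceil\lambda\rceil-1$. This also shows that $E$ embeds, by Theorem \ref{conn}. The value $\lceil\lambda\rceil-1$ is attained by $\Lambda_0$. For a polydisk, replacing $\Lambda$ by its bounding rectangle does not change $\ell_\Omega(\Lambda)$. So it suffices to consider rectangles, with $(m+1)(n+1)$ lattice points and $N=\ell_\Omega(\Lambda)=\lambda(m+\beta n)$. Put $s=m+n\geq1$.

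If $s\leq3$, then $mn\leq s-1$ and $|\Delta(N)|\geq\lceil\lambda s\rceil$. Hence
\[ \delta(\Lambda)\geq\lceil\lambda s\rceil-2s+1\geq\lceil\lambda\rceil-1. \]
If $s\geq4$, we use
\[ |\Delta(N)|\geq\sum_{j\geq0}\max\{N-\alpha j,0\}\geq\frac{N^2}{2\alpha}+\frac N2. \]
The volume inequality gives $N^2/2\alpha>(m+\beta n)^2/4\beta\geq mn$. Therefore
\[ \delta(\Lambda)>\left(\frac\lambda2-1\right)s\geq2\lambda-4\geq\lambda-1, \]
and so again $\delta(\Lambda)\geq\lceil\lambda\rceil-1$.
\end{proof}

\end{document}
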